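\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,stmaryrd}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\iv}[1]{\llbracket #1\rrbracket}
\newcommand{\BP}{\textup{\textsc{$k$-Bin Packing}}}
\newcommand{\SubS}{\textup{\textsc{Subset Sum}}}
\newcommand{\VSS}{\textup{\textsc{Vector Subset Sum}}}
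\newcommand{\SoP}{\textup{\textsc{Sum of Products}}}
\newcommand{\COV}{\textup{\textsc{\#OV}}}

\title{Beating Dynamic Programming for Bin Packing and Subset Sum,\\ and Ryser's Formula for the Permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whether $n$ items fit into $k$ bins of capacity $T$ can be decided in time $\Oh(nT^{k-1})$ by a dynamic program from the 1960s. For $k=2$ this is Bellman's algorithm for Subset Sum. Bringmann, D\"urr and W\k{e}grzycki asked whether the exponent $k-1$ can be lowered at the price of a factor $2^{o(n)}$. Their question is about instances with $n\le C(k-1)\log T$ for a constant $C$, and for large $C$ no polynomial improvement was known. We obtain one for every $C$: a randomised algorithm with running time $\Oh(T^{(k-1)(1-\eps)})$, where $\eps=\Omega(1/(C\log^4C))$. Similarly, we count the solutions of a Subset Sum instance with target $t$ and $n\le C\log t$ items in time $\Oh(t^{1-\eps})$. Since our saving depends on $C$, the question as posed remains open. We show that a positive answer would follow from a uniform saving for counting orthogonal vectors in logarithmic dimension.

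Our main tool replaces long integers in certain sums of products by integers of constant size, at a small exponential cost. It also gives a deterministic algorithm that computes the permanent of an $n\times n$ matrix of $b$-bit integers in time $2^{0.9995n}\cdot b^{\Oh(1)}$. To our knowledge this is the first unconditional improvement of the base $2$ in Ryser's 1963 bound for general matrices, even with entries in $\{0,1\}$.
\end{abstract}

\section{Introduction}

In \BP{} we are given positive integers $s_1,\dots,s_n$ and a capacity $T$, and we must decide whether the items can be split into $k$ bins of load at most $T$ each. Throughout, $k\ge2$ is fixed. Tracking the loads of all bins but one gives a dynamic program that runs in time $\Oh(nT^{k-1})$~\cite{Rot66,LM69}.

The case of two bins is essentially \SubS, which asks whether some of the items sum to a target $t$. Bellman~\cite{Bel57} solved it in time $\Oh(nt)$. Later work brought this down to near-linear time in $n+t$~\cite{Bri17}, and recently to almost-linear time in $n$ and the largest item~\cite{CMZ26a,JM26}. None of these algorithms is polynomially faster than $t$ when the items are comparable to the target.

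Fine-grained complexity offered an explanation. Abboud, Bringmann, Hermelin and Shabtay~\cite{ABHS22} ruled out time $2^{o(n)}t^{1-\eps}$ for \SubS{} under the Strong Exponential Time Hypothesis (SETH). Improving on Jansen et al.~\cite{JKMS13}, Bringmann, D\"urr and W\k{e}grzycki~\cite{BDW26} ruled out time $2^{o(n)}T^{o(k)}$ for \BP{} under the Exponential Time Hypothesis (ETH). Refutations of both hypotheses were announced in October 2026~\cite{Ope26a,Cla26}. They remove the explanation, but they are not known to give faster algorithms for either problem. Our results do not depend on them.

\subsection{Faster Algorithms for Bin Packing and Subset Sum}

The main problem left open in~\cite{BDW26} is whether \BP{} can be solved in time $2^{o(n)}T^{k-1-\eps}$ for some $\eps>0$. Call $n/((k-1)\log T)$ the \emph{density} of an instance. If the density tends to infinity, then the dynamic program already runs in time $2^{o(n)}$. So the question concerns instances of constant density, and the reductions in~\cite{ABHS22,BDW26} indeed produce such instances.

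At small densities the dynamic program loses to exponential-time algorithms, such as the $\Oh((2-\eps_k)^n)$-time algorithm of Nederlof et al.~\cite{NPSW23}. For \SubS, meet-in-the-middle~\cite{HS74} is faster than $t$ when $n/\log t<2$, and a recent $\Oh(2^{0.49n})$-time algorithm~\cite{Ope26b} moves this threshold to about $2.04$; see~\cite{AKKN16} for the role of density. We know of no polynomial improvement for either problem at large constant densities. Our first main result provides one at all of them.

\begin{theorem}\label{thm:bp}
For every constant $C\ge2$ there is $\eps=\Omega(1/(C\log^4C))$ such that, for every $k\ge2$, \BP{} with $n\le C(k-1)\log T$ items can be solved by a randomised algorithm in time $\Oh(T^{(k-1)(1-\eps)})$.
\end{theorem}

\begin{theorem}\label{thm:ss}
For every constant $C\ge2$ there is $\eps=\Omega(1/(C\log^4C))$ such that the solutions of a \SubS{} instance with target at most $t$ and $n\le C\log t$ items can be counted by a randomised algorithm in time $\Oh(t^{1-\eps})$.
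\end{theorem}

The reductions in~\cite[Section~8]{BDW26} preserve the condition $n=\Oh(\log T)$. Hence the dynamic program can also be beaten at every constant density for \textsc{$k$-way Partition} and for makespan minimisation on $k$ identical or uniform machines. Table~\ref{tab:results} lists our results.

\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
Problem & Previous & Our Result & \\
\midrule
\BP & $T^{k-1}$ \cite{Rot66,LM69} & $T^{(k-1)(1-\eps)}$ & Theorem~\ref{thm:bp}\\
\SubS & $t$ \cite{Bel57} & $t^{1-\eps}$ & Theorem~\ref{thm:ss}\\
\VSS{} in $d$ dimensions & $T^{d}$ [folklore] & $T^{d(1-\eps)}$ & Corollary~\ref{cor:vss}\\
Permanent of an integer matrix & $2^{n-\Omega(\sqrt n)}$ \cite{Li26} & $2^{0.9995n}$ & Theorem~\ref{thm:per}\\
\bottomrule
\end{tabular}
\caption{Running times, up to factors polynomial in the input length. The first three rows are for an arbitrary constant density, and $\eps>0$ depends on that density. The algorithm in the last row is deterministic.}
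\label{tab:results}
\end{table}

\paragraph{Towards a uniform saving?}
The question of~\cite{BDW26} asks for a single $\eps$ that works at all densities. We do not achieve this. We do show that the remaining obstacle has nothing to do with large numbers. Let \COV{} be the problem of counting the orthogonal pairs between two lists of $N$ vectors in $\{0,1\}^d$. For $d=c\log N$ it can be solved in time $N^{2-1/\Oh(\log c)}$~\cite{AWY15,CW16}. Whether the saving can be made independent of $c$ is, as far as we know, open.

\begin{theorem}\label{thm:ov}
Suppose there is $\eps>0$ such that, for every $c$, \COV{} in dimension $c\log N$ can be solved in time $\Oh(N^{2-\eps})$. Then \BP{} can be solved in time $2^{o(n)}T^{(k-1)(1-\eps/8)}$, and \SubS{} in time $2^{o(n)}t^{1-\eps/8}$.
\end{theorem}

Thus any hypothesis that makes the exponent $k-1$ optimal for \BP{} also implies quadratic hardness of \COV{} in logarithmic dimension.

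\subsection{A Faster Algorithm for the Permanent}

Our method applies to another classical bound. Ryser's formula~\cite{Rys63} computes the permanent of an $n\times n$ matrix with $2^n\poly(n)$ operations. For integer matrices, a sequence of improvements~\cite{BF02,Bjo16,BKW19} has led to Li's bound of $2^{n-\Omega(\sqrt n)}$~\cite{Li26}. A base below $2$ was known over finite rings of constant size~\cite{BW19}, modulo certain prime powers~\cite{BHL17}, for sparse matrices, and under the asymptotic rank conjecture~\cite{BKKN25}. The recent subexponential algorithms for Hamiltonicity and bounded-width Set Cover~\cite{KKN26,CMZ26b} rely on a sparsification that keeps just one solution, so they do not count. Our second main result needs no assumption on the matrix.

\begin{theorem}\label{thm:per}
The permanent of an $n\times n$ matrix with integer entries of absolute value at most $2^b$ can be computed deterministically in time $2^{0.9995n}\cdot b^{\Oh(1)}$.
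\end{theorem}

In particular, the perfect matchings of any bipartite graph with $n$ vertices on each side can be counted in time $\Oh(2^{0.9995n})$. We have not optimised the constant. The algorithm works on the bits of the entries, so it does not give smaller arithmetic circuits.

\section{Technical Overview}

\subsection{A Common Problem}

The number of solutions of a \SubS{} instance is a Fourier coefficient of a product (see, e.g.~\cite{LN10}). It equals
\[
\frac1M\sum_{\theta=0}^{M-1}\omega^{-t\theta}\prod_{j=1}^n\bigl(1+\omega^{s_j\theta}\bigr),
\]
where $\omega$ is a primitive $M$-th root of unity and $M\approx nt$. \BP{} has a similar formula with $k-1$ frequencies. Splitting the frequencies into two halves turns both sums into instances of the following problem.

\begin{center}
\begin{tabularx}{0.95\textwidth}{@{}lX@{}}
\multicolumn{2}{@{}l}{\SoP}\\
\textbf{Input:} & Lists $(\alpha_a,u_a)_{a\in A}$ and $(\beta_b,v_b)_{b\in B}$ with $|A|,|B|\le N$, where $\alpha_a,\beta_b\in\Z$ and $u_a,v_b\in\Z^n$. All numbers have absolute value at most $2^\ell$.\\
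\textbf{Task:} & Compute $\sum_{a\in A}\sum_{b\in B}\alpha_a\beta_b\prod_{j=1}^n(u_{a,j}+v_{b,j})$.
\end{tabularx}
\end{center}

Evaluating all $N^2$ terms matches the running time of the dynamic program, and constant density translates into $n=\Oh(\log N)$. We prove the following.

\begin{theorem}\label{thm:sop}
For every constant $C\ge2$ there is $\eps=\Omega(1/(C\log^4C))$ such that \SoP{} with $n\le C\log N$ can be solved by a randomised algorithm in time $\Oh(N^{2-\eps})\cdot\ell^{\Oh(1)}$.
\end{theorem}

If the entries of the vectors are bounded by a constant, then each product depends only on how often each value occurs among the sums $u_{a,j}+v_{b,j}$. Such functions are within reach of the polynomial method of Alman and Williams~\cite{AW15}. Our entries are long, however, and the answer is needed to full precision. The work lies in closing this gap.

\subsection{Shrinking the Numbers}

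The answer has $\Oh(\ell n)$ bits. Chinese remaindering with distinct primes therefore needs primes of size about $\ell n$. Repeating it, as Kedlaya and Umans~\cite{KU11} do, never brings the entries below about $n$.

We use the moduli $p^e$ with $e\approx5n/\ell$ instead, and then the primes $p\le\ell^2$ suffice. Write each factor as $\bar x_j+pz_j$, where $\bar x_j$ is the sum of the residues of $u_{a,j}$ and $v_{b,j}$ modulo $p$. Expand the product. Modulo $p^e$, only the terms with fewer than $e$ factors $pz_j$ survive. Each $z_j$ is a part depending on $a$ plus a part depending on $b$, so these factors can be moved into the weights $\alpha_a$ and $\beta_b$. What remains are $2^{\Oh(n\log\ell/\ell)}$ instances whose entries have $\Oh(\log\ell)$ bits.

We repeat this until the bit length reaches a constant $L$ of our choice. The costs of the rounds form a geometric series that is dominated by its last terms. So the total overhead is $2^{\Oh(n\log L/L)}$, and the final entries are at most $L^2$.

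Iterated Chinese remaindering with prime powers and derivatives is an idea of Bhargava, Ghosh, Guo, Kumar and Umans~\cite{BGGKU22}, who used it for multipoint evaluation. Permanents modulo prime powers were studied in~\cite{BHL17}, and recovery from short Taylor expansions also appears in~\cite{Ope26a}. What we add is the observation that, for sums over pairs, a short expansion yields few instances of the \emph{same} problem, and that this overhead can be made smaller than the available saving.

\subsection{Gaining More Than We Lose}

The overhead is about $n/L$ in the exponent. So we need an algorithm for entries up to $L^2$ whose saving decays much more slowly than $1/L$. In both of our applications it decays only polylogarithmically in $L$.

\paragraph{Bin Packing and Subset Sum.}
Counting each value separately would need about $L^2$ counters, which is too many. We therefore pass once more to a modulus $p^e$ and replace each factor by a power of a primitive root. The product is then determined by the sum of the exponents. Adding the exponents bit by bit needs only $\Oh(\log L)$ counters. We treat these with probabilistic polynomials and rectangular matrix multiplication, following~\cite{AWY15,AW15}.

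\paragraph{The Permanent.}
Here no randomness is needed. We apply Ryser's formula to all but $m$ columns, in the spirit of~\cite{Bjo16,BKW19}. This leaves $2^{n-m}$ evaluations of a polynomial in which each monomial omits exactly $m$ variables. Dividing by the product of all variables gives a polynomial of degree $m$ in the reciprocals $1/(u_{a,j}+v_{b,j})$. Once the entries are at most $L^2$, each reciprocal is a matrix of rank at most $L^2$. For $m=\Theta(n/\log L)$, one rectangular matrix product then performs all the evaluations.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} collects the facts that we cite. Section~\ref{sec:shrink} shrinks the numbers, and Section~\ref{sec:sop} proves Theorem~\ref{thm:sop}. Section~\ref{sec:bp} treats \BP{} and \SubS. Section~\ref{sec:per} treats the permanent and depends only on Sections~\ref{sec:prelim} and~\ref{sec:shrink}. Section~\ref{sec:ov} proves Theorem~\ref{thm:ov}.

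\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, $\eu$ is Euler's number, and $[n]=\{1,\dots,n\}$. The bracket $\iv{E}$ is $1$ if $E$ holds and $0$ otherwise. For a vector $x$ and a set $S\subseteq[n]$, let $x^S=\prod_{j\in S}x_j$, and let $x|_S$ be the restriction of $x$ to $S$. For a multilinear polynomial $f$, let $\partial_Sf$ be its derivative with respect to all variables in $S$. That is, $\partial_Sx^R=x^{R\setminus S}$ if $S\subseteq R$, and $\partial_Sx^R=0$ otherwise.

Running times count bit operations on a random-access machine. Constants in running times may depend on $k$, $C$ and $\delta$, whereas the constants in our bounds on $\eps$ are absolute. As in~\cite{BDW26}, time $2^{o(n)}X$ means time $\Oh(2^{\delta n}X)$ for every fixed $\delta>0$. Randomised algorithms err with probability at most $1/3$. Every randomised subroutine below has a unique correct output. So we can repeat it and take the majority, at a cost logarithmic in the number of calls, and assume that all calls succeed.

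\begin{fact}\label{fact:binom}
For reals $x\ge1$ and $0<d\le n$ we have $\sum_{0\le i\le d}\binom nix^i\le(\eu nx/d)^d$.
\end{fact}
\begin{proof}
For $i\le d$ we have $x^i\le(nx/d)^d(d/n)^i$, and $\sum_i\binom ni(d/n)^i\le\eu^d$.
\end{proof}

\begin{fact}[Rosser and Schoenfeld~\cite{RS62}]\label{fact:primes}
For $x\ge41$, the product of all primes $p\le x$ exceeds $2^x$.
\end{fact}

\begin{lemma}[Coppersmith~\cite{Cop82}]\label{lem:mm}
Let $M\le N^{0.1}$. An $N\times M$ matrix and an $M\times N$ matrix with $w$-bit integer entries can be multiplied deterministically in time $N^{2+o(1)}w^{\Oh(1)}$.
\end{lemma}

\section{Shrinking the Numbers}\label{sec:shrink}

To cover the permanent as well, we allow any multilinear polynomial in place of the product.

\begin{definition}
An \emph{instance} $I$ consists of a multilinear polynomial $f\in\Z[x_1,\dots,x_n]$, given as a list of $|f|$ monomials, and of lists $(\alpha_a,u_a)_{a\in A}$ and $(\beta_b,v_b)_{b\in B}$. Here $\alpha_a,\beta_b\in\Z$ are the \emph{weights}, the coordinates of $u_a,v_b\in\Z^n$ are the \emph{entries}, and $|A|,|B|\le N\le2^n$. Its \emph{value} is
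\[
\val(I)=\sum_{a\in A}\sum_{b\in B}\alpha_a\beta_b\,f(u_a+v_b).
\]
The instance is \emph{$\ell$-bounded} if all entries have absolute value at most $2^\ell$, and all weights and all coefficients of $f$ have absolute value at most $2^{\ell n}$.
\end{definition}

\begin{observation}\label{obs:crt}
Let $\ell\ge7$ be an integer, let $I$ be $\ell$-bounded, and let $e=\lceil5n/\ell\rceil$. Given $\val(I)\bmod p^e$ for all primes $p\le\ell^2$, we can compute $\val(I)$ in time $\poly(n,\ell)$.
\end{observation}
\begin{proof}
We have $|f(u_a+v_b)|\le2^{\ell n}(1+2^{\ell+1})^n\le2^{(2\ell+2)n}$. There are at most $2^{2n}$ pairs, and $|\alpha_a\beta_b|\le2^{2\ell n}$. Hence $2|\val(I)|\le2^{(4\ell+4)n+1}\le2^{5\ell n}$. By Fact~\ref{fact:primes}, the product of the moduli exceeds $2^{\ell^2e}\ge2^{5\ell n}$. So the Chinese remainder theorem recovers $\val(I)$, including its sign.
\end{proof}

The reduction changes the polynomial, but only in a limited way. We call $g$ an \emph{$S$-descendant} of $f$ if every monomial of $g$ occurs in $\partial_Sf$, and has coefficient $1$ in $g$ whenever it has coefficient $1$ in $\partial_Sf$. A descendant of a descendant of $f$ is again a descendant of $f$: we take the union of the two sets if they are disjoint, and otherwise the polynomial is zero. Every descendant of a single monomial $x^J$ is zero or of the form $x^{J'}$.

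We first describe one round. Let $\varphi(\ell)=(\log\ell)/\ell$.

\begin{lemma}\label{lem:round}
Let $\ell\ge2^{10}$ be an integer and let $I$ be an $\ell$-bounded instance with polynomial $f$. There is a list of at most $\ell^22^{6n\varphi(\ell)}$ instances whose values determine $\val(I)$. Each of them has the same index sets as $I$, a descendant of $f$ as its polynomial, entries in $[\ell^2]$, and weights and coefficients in $\{0,\dots,\ell^{2n}\}$. Constructing the list and recovering $\val(I)$ takes time $(N+|f|)\poly(n,\ell)$ per instance.
\end{lemma}
\begin{proof}
Let $e=\lceil5n/\ell\rceil\le n$. By Observation~\ref{obs:crt} it suffices to compute $\val(I)\bmod p^e$ for each prime $p\le\ell^2$. Fix $p$ and write
\[
u_a=\bar u_a+p\,\hat u_a,\qquad v_b=\bar v_b+p\,\hat v_b,\qquad\text{where }\bar u_a,\bar v_b\in[p]^n\text{ and }\hat u_a,\hat v_b\in\Z^n.
\]
A multilinear polynomial satisfies $f(x+y)=\sum_Sy^S\,\partial_Sf(x)$. Take $x=\bar u_a+\bar v_b$ and $y=p\hat u_a+p\hat v_b$, and expand $y^S$. This gives
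\[
f(u_a+v_b)=\sum_{\substack{S_1,S_2\subseteq[n]\\S_1\cap S_2=\emptyset}}(p\hat u_a)^{S_1}\,(p\hat v_b)^{S_2}\;\partial_{S_1\cup S_2}f(\bar u_a+\bar v_b).
\]
The terms with $|S_1|+|S_2|\ge e$ vanish modulo $p^e$. For every other pair $(S_1,S_2)$, define an instance $I_{p,S_1,S_2}$ with vectors $\bar u_a,\bar v_b$ and with weights and polynomial
\[
\alpha_a(p\hat u_a)^{S_1}\bmod p^e,\qquad\beta_b(p\hat v_b)^{S_2}\bmod p^e,\qquad\partial_{S_1\cup S_2}f\bmod p^e.
\]
All residues are taken in $\{0,\dots,p^e-1\}$, and $p^e\le\ell^{2n}$. The new instances have the stated form, and
\[
\val(I)\equiv\sum_{S_1,S_2}\val(I_{p,S_1,S_2})\pmod{p^e}.
\]
Since $e-1<5n/\ell$, Fact~\ref{fact:binom} bounds the number of pairs $(S_1,S_2)$ by
\[
\sum_{i\le5n/\ell}\binom ni2^i\le(2\ell)^{5n/\ell}\le2^{6n\varphi(\ell)}.
\]
There are at most $\ell^2$ primes, and all numbers involved have $\poly(n,\ell)$ bits.
\end{proof}

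\begin{lemma}[Shrinking Lemma]\label{lem:shrink}
Let $\ell\ge L\ge2^{10}$ be integers and let $I$ be an $\ell$-bounded instance with polynomial $f$. Then $\val(I)$ can be computed deterministically from the values of at most
\[
\ell^6\,2^{18n\varphi(L)}
\]
instances, with $(N+|f|)\poly(n,\ell)$ additional time per instance. Each of them is $L$-bounded and has the same index sets as $I$, a descendant of $f$ as its polynomial, entries in $[L^2]$, and non-negative weights.
\end{lemma}
\begin{proof}
Set $\ell_0=\ell$. As long as $\ell_i>L$, set $\ell_{i+1}=\max\{L,\lceil2\log\ell_i\rceil\}$. This gives a sequence $\ell_0>\dots>\ell_r=L$. Applied with parameter $\ell_i$, Lemma~\ref{lem:round} outputs instances that are $\lceil2\log\ell_i\rceil$-bounded. So we can apply it recursively with the parameters $\ell_0,\dots,\ell_r$ in turn. The instances of the last round have the stated form, and their number is at most
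\[
\prod_{i=0}^r\ell_i^2\cdot2^{6n\sum_{i=0}^r\varphi(\ell_i)}.
\]
For $i\le r-2$ we have $\ell_{i+1}=\lceil2\log\ell_i\rceil\le\sqrt{\ell_i}\le\ell_i/4$. Hence $\prod_{i<r}\ell_i\le\ell^2$, and the first factor is at most $\ell^6$. Moreover, $\varphi$ is decreasing on $[4,\infty)$ and satisfies $\varphi(4x)\le\varphi(x)/2$ there. Thus $\varphi(\ell_i)\le\varphi(\ell_{i+1})/2$ for $i\le r-2$. This gives $\sum_{i<r}\varphi(\ell_i)\le2\varphi(L)$, and the whole sum is at most $3\varphi(L)$. The recursion has depth at most $\ell$, so the time bound follows from Lemma~\ref{lem:round}.
\end{proof}

\section{A Subquadratic Algorithm for Sum of Products}\label{sec:sop}

The two lemmas in this section are versions of results of Alman and Williams~\cite{AW15}. We prove them in the form that we need. For $x\in\{0,1\}^n$, let $|x|=\sum_jx_j$.

\begin{lemma}\label{lem:poly}
Let $\lambda\ge1$ and $D=9\sqrt{n\lambda}$. We can sample multilinear polynomials $P_0,\dots,P_n\in\Z[x_1,\dots,x_n]$ of degree at most $D$, with coefficients of $\poly(n)$ bits, such that for every $x\in\{0,1\}^n$,
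\[
\Pr\bigl[P_c(x)=\iv{|x|=c}\text{ for all }c\bigr]\ge1-2\eu^{-2\lambda}\log n.
\]
Sampling takes time $\poly(n)\cdot\bigl(\sum_{i\le D}\binom ni\bigr)^2$.
\end{lemma}
\begin{proof}
If $n\le16\lambda$, take the exact multilinear polynomials, whose degree is at most $n\le4\sqrt{n\lambda}$.

Otherwise let $n'=\lceil n/4\rceil\le0.3n$. Sample $n'$ coordinates independently and uniformly, and let $x'\in\{0,1\}^{n'}$ list the values of $x$ at these coordinates. Recursively and independently, sample $P'_0,\dots,P'_{n'}$ for $n'$ variables. By Hoeffding's inequality, with probability at least $1-2\eu^{-2\lambda}$,
\begin{equation}\label{eq:hoeffding}
\bigl||x|-n|x'|/n'\bigr|\le n\sqrt{\lambda/n'}\le2\sqrt{n\lambda}.
\end{equation}
For $c'\in\{0,\dots,n'\}$, let $W_{c'}$ be the set of integers in $[0,n]$ within distance $2\sqrt{n\lambda}$ of $nc'/n'$. It consists of at most $4\sqrt{n\lambda}+1$ consecutive integers. By Newton interpolation, the function $z\mapsto\iv{z=c}$ agrees on $W_{c'}$ with an integer combination $Q_{c,c'}(z)$ of the binomials $\binom zi$ with $i\le4\sqrt{n\lambda}$. On Boolean inputs, $\binom{|x|}i$ is the $i$-th elementary symmetric polynomial. Let $P_c$ be the multilinear reduction of
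\[
\sum_{c'=0}^{n'}P'_{c'}(x')\,Q_{c,c'}(|x|).
\]
If~\eqref{eq:hoeffding} holds and the polynomials $P'_{c'}$ are correct on $x'$, then all $P_c$ are correct on $x$. The recursion has at most $\log n$ levels, which gives the error bound. By induction, the degree is at most $9\sqrt{0.3n\lambda}+4\sqrt{n\lambda}\le D$. Each level multiplies $\poly(n)$ pairs of polynomials with at most $\sum_{i\le D}\binom ni$ monomials each, and adds $\poly(n)$ bits to the coefficients.
\end{proof}

\begin{lemma}\label{lem:batch}
Let $q$, $h$ and $K\ge9$ be constants and let $n=\Theta(\log N)$. Suppose that
\[
M:=(qK)^{9hn/K}\le N^{0.05}\qquad\text{and}\qquad g:=2^{n/K^2}\le N^{0.1}.
\]
We are given $J\subseteq[n]$, functions $\chi_1,\dots,\chi_h\colon[2q]\to\{0,1\}$ and $F_1,\dots,F_h\colon\{0,\dots,n\}\to\Z$, and two lists of at most $N$ weighted vectors in $[q]^n$. All weights and function values have $\poly(n)$ bits. Then
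\[
\sum_{a\in A}\sum_{b\in B}\alpha_a\beta_b\,G(u_a,v_b),\qquad\text{where }G(u,v)=\prod_{i=1}^hF_i\Bigl(\sum_{j\in J}\chi_i(u_j+v_j)\Bigr),
\]
can be computed by a randomised algorithm in time $N^{2+o(1)}/g^2$.
\end{lemma}
\begin{proof}
Assume that $N$ is large. Sample $P_0,\dots,P_n$ from Lemma~\ref{lem:poly} with $\lambda=n/K^2$, and expand the polynomial
\[
\prod_{i=1}^h\ \sum_{c=0}^nF_i(c)\,P_c(x_{i,1},\dots,x_{i,n}).
\]
It is multilinear in $hn$ variables and has degree at most $9hn/K$. Let $\tilde G(u,v)$ be its value at $x_{i,j}=\iv{j\in J}\,\chi_i(u_j+v_j)$. For every fixed pair $(u,v)$, we have $\tilde G(u,v)=G(u,v)$ except with probability $2h\eu^{-2\lambda}\log n$.

A monomial of degree $d$ depends on $u$ only through a set $U$ of at most $d$ coordinates. So it is a sum, over $y\in[q]^U$, of $\iv{u|_U=y}$ times a function of $v$. By Fact~\ref{fact:binom}, this writes $\tilde G$ as a sum of at most
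\[
\sum_{d\le9hn/K}\binom{hn}dq^d\le(\eu qK/9)^{9hn/K}\le M
\]
products of a function of $u$ and a function of $v$. In other words, $\tilde G(u,v)=\langle X(u),Y(v)\rangle$ for vectors $X(u),Y(v)\in\Z^{\lfloor M\rfloor}$ with $\poly(n)$-bit coordinates. Computing all vectors $X(u_a)$ and $Y(v_b)$ takes time $(M^2+NM)\poly(n)\le N^{1.05+o(1)}$.

Split $A$ and $B$ into $\Oh(N/g)$ groups of size at most $g$. For groups $A'$ and $B'$,
\[
\Bigl\langle\sum_{a\in A'}\alpha_aX(u_a),\ \sum_{b\in B'}\beta_bY(v_b)\Bigr\rangle=\sum_{a\in A'}\sum_{b\in B'}\alpha_a\beta_b\,\tilde G(u_a,v_b).
\]
Since $M\le(N/g)^{0.1}$, Lemma~\ref{lem:mm} computes these inner products for all pairs of groups in time $N^{2+o(1)}/g^2$. For a fixed pair of groups, the result equals the corresponding sum for $G$ except with probability
\[
g^2\cdot2h\eu^{-2\lambda}\log n=2h\,(2/\eu)^{2\lambda}\log n\le1/3.
\]
We repeat the procedure $\Oh(\log N)$ times and take the majority value for each pair of groups. With probability at least $2/3$ all these values are correct, and we output their sum.
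\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sop}]
Let $K$ be the least power of two such that $K\ge4$ and $K\ge10^4C\log^2K$. Then $K=\Oh(C\log^2C)$. Set
\[
L=K^3,\qquad q=L^2=K^6,\qquad h=1+\log q\le7\log K.
\]
We may assume that $N$ is large and that $\ell\ge L$. By adding unused coordinates we may also assume that $n=\lfloor C\log N\rfloor$, so that $N\le2^n$. The input is then an $\ell$-bounded instance whose polynomial is a single monomial.

\paragraph{Shrinking.}
Apply Lemma~\ref{lem:shrink} and discard the instances with polynomial zero. Each remaining instance $I$ is $L$-bounded, has entries in $[q]$, and has polynomial $x^J$ for some $J\subseteq[n]$. By Observation~\ref{obs:crt}, it suffices to compute $\val(I)\bmod p^e$ for every prime $p\le q$, where $e=\lceil5n/L\rceil$.

\paragraph{Passing to exponents.}
Fix $p$ and a primitive root $\gamma\in[p-1]$ modulo $p$. For $c\in[2q]$ not divisible by $p$, let $m(c)\in\{0,\dots,p-2\}$ satisfy $c\equiv\gamma^{m(c)}\pmod p$, and define the integer $\mu(c)=\gamma^{m(c)}$. For $c$ divisible by $p$, set $m(c)=\mu(c)=0$. In both cases $p$ divides $c-\mu(c)$. Writing $c_j=u_{a,j}+v_{b,j}$, we therefore have
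\begin{equation}\label{eq:last}
\prod_{j\in J}c_j\equiv\sum_{\substack{S\subseteq J\\|S|<e}}\ \prod_{j\in S}\bigl(c_j-\mu(c_j)\bigr)\prod_{j\in J\setminus S}\mu(c_j)\pmod{p^e}.
\end{equation}
We enumerate the sets $S$ and all $y,z\in[q]^S$. For each choice, we keep only the indices $a$ with $u_a|_S=y$ and the indices $b$ with $v_b|_S=z$. On these sublists the product over $S$ in~\eqref{eq:last} is a known constant.

For the other product, let $\chi_i(c)$ be the bit of weight $2^{i-1}$ in $m(c)$ for $1\le i<h$, and let $\chi_h(c)=\iv{p\text{ divides }c}$. Then
\[
\prod_{j\in J\setminus S}\mu(c_j)=\Bigl\llbracket\sum_{j\in J\setminus S}\chi_h(c_j)=0\Bigr\rrbracket\cdot\prod_{i=1}^{h-1}\gamma^{\,2^{i-1}\sum_{j\in J\setminus S}\chi_i(c_j)}.
\]
This has the form required by Lemma~\ref{lem:batch}, with function values of $\Oh(n)$ bits. The conditions of that lemma hold, because
\[
\log M=\frac{9hn}K\cdot7\log K\le\frac{441\,C\log^2K}K\log N\le0.05\log N
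\]
and $\log g\le(C/K^2)\log N\le0.1\log N$. So one call to Lemma~\ref{lem:batch} handles each choice of $(S,y,z)$.

\paragraph{Running time.}
By Fact~\ref{fact:binom}, the number of triples $(S,y,z)$ is at most $(\eu q^2L/5)^{5n/L}\le2^{25n\varphi(L)}$. Together with Lemma~\ref{lem:shrink}, the total number of calls is at most
\[
q\,\ell^6\,2^{43n\varphi(L)}=q\,\ell^6\,2^{129n(\log K)/K^3}\le q\,\ell^6\,2^{n/(2K^2)}.
\]
Each call takes time $N^{2+o(1)}2^{-2n/K^2}$, and the remaining work is $N\poly(n,\ell)$ per call. As $n>C\log N-1$, the total time is
\[
N^{2+o(1)}\,2^{-3n/(2K^2)}\,\ell^{\Oh(1)}\le\Oh(N^{2-C/K^2})\cdot\ell^{\Oh(1)}.
\]
Finally, $C/K^2=\Omega(1/(C\log^4C))$.
\end{proof}

\section{Bin Packing and Subset Sum}\label{sec:bp}

We state the reductions for an arbitrary \SoP{} algorithm, so that we can reuse them in Section~\ref{sec:ov}. Throughout this section, $C\ge2$ and $0<\eps<1$ are constants that satisfy the following.
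\begin{quote}
$(\ast)$\quad \SoP{} with $n\le6C\log N$ can be solved in time $\Oh(N^{2-\eps})\cdot\ell^{\Oh(1)}$.
\end{quote}
We first extend $(\ast)$ to complex inputs.

\begin{lemma}\label{lem:complex}
Let $\Gamma\ge1$ be a constant and let $n\le6C\log N$. Suppose that the weights and entries of a \SoP{} input are complex numbers of modulus at most $\Gamma$, each computable to $w$ bits in time $\poly(w,\log N)$. Then the sum can be approximated within $1/3$ in time $N^{2-\eps}(\log N)^{\Oh(1)}$.
\end{lemma}
\begin{proof}
Replace each number by an element of $2^{-w}\Z[\iu]$ at distance at most $2^{-w}$. Each summand is a product of $n+2$ factors. These have modulus at most $4\Gamma$ before and after rounding, and they change by at most $2^{1-w}$. So the sum changes by at most $N^2(n+2)2^{1-w}(4\Gamma)^{n+1}$, which is below $1/3$ for some $w=\Oh(\log N)$.

Multiply all numbers by $2^w$. This scales the sum by $2^{w(n+2)}$ and makes it a Gaussian integer $x+\iu y$. We have $|x|,|y|<Q/2$ for some power of two $Q$ with $\Oh(\log^2N)$ bits. The map $\iu\mapsto Q$ is a ring homomorphism from $\Z[\iu]$ to $\Z/(Q^2+1)$. So replacing $\iu$ by $Q$ in all inputs gives an integer input whose answer is congruent to $x+Qy$ modulo $Q^2+1$. We compute that answer by $(\ast)$. It determines $x$ and $y$, because the numbers $x+Qy$ with $|x|,|y|<Q/2$ are distinct and differ by less than $Q^2$.
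\end{proof}

\subsection{Subset Sum}

\begin{lemma}\label{lem:ss}
The solutions of a \SubS{} instance with target at most $t$ and $n\le3C\log t$ items can be counted in time $\Oh(t^{1-\eps/3})$.
\end{lemma}
\begin{proof}
Let $t^*\le t$ be the target. We may assume that all items are at most $t$. Let $N=\lceil\sqrt{nt+1}\,\rceil$, $M=N^2$ and $\omega=\eu^{2\pi\iu/M}$. The target and all subset sums lie in $[0,M)$. So the number $Z$ of solutions satisfies
\[
MZ=\sum_{\theta=0}^{M-1}\omega^{-t^*\theta}\prod_{j=1}^n\bigl(1+\omega^{s_j\theta}\bigr).
\]
Write $\theta=a+Nb$ with $0\le a,b<N$. Then $1+\omega^{s_j\theta}=\omega^{s_ja}(\omega^{-s_ja}+\omega^{s_jNb})$. Hence the right-hand side is a sum of products with
\[
u_{a,j}=\omega^{-s_ja},\qquad v_{b,j}=\omega^{s_jNb},\qquad\alpha_a=\omega^{(s_1+\dots+s_n-t^*)a},\qquad\beta_b=\omega^{-t^*Nb}.
\]
Since $N\ge\sqrt t$, we have $n\le6C\log N$. Lemma~\ref{lem:complex} and rounding give $MZ$ in time $t^{1-\eps/2}(\log t)^{\Oh(1)}$.
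\end{proof}

\subsection{Bin Packing}

We first turn the capacities into exact targets. The next lemma is a variant of one in~\cite{BDW26}, which builds on~\cite{RW25}.

\begin{lemma}\label{lem:slack}
For every integer $\tau\ge1$ we can compute, in time $\poly(k,\log\tau)$, a list of at most $k\ln\tau+1$ positive integers with sum $\tau$ that has the following property. For all non-negative integers $t_1,\dots,t_k$ with sum $\tau$, the list can be partitioned into $k$ parts with sums $t_1,\dots,t_k$.
\end{lemma}
\begin{proof}
Output $\lceil\tau/k\rceil$, subtract it from $\tau$, and repeat until $\tau=0$. Each step shrinks $\tau$ by a factor of at least $1/(1-1/k)$, which bounds the length of the list. The largest $t_i$ is at least $\lceil\tau/k\rceil$. Put the first number into that part and continue by induction.
\end{proof}

\begin{lemma}\label{lem:bp}
\BP{} with $n\le C(k-1)\log T$ items can be solved in time $\Oh(T^{(k-1)(1-\eps/4)})$.
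\end{lemma}
\begin{proof}
Assume that $T$ is large, and let $\tau=kT-\sum_js_j$. If $\tau<0$ or some item exceeds $T$, we reject. If $\tau>0$, we add the numbers from Lemma~\ref{lem:slack} as new items. The items $s_1,\dots,s_{n'}$ now sum to $kT$. The original instance is feasible if and only if they can be partitioned into $k$ parts of sum exactly $T$. For large $T$,
\[
n'\le n+k\ln(kT)+1\le n+k\log T\le2C(k-1)\log T.
\]
For $k=2$ this is a \SubS{} instance with target $T$, and Lemma~\ref{lem:ss} applies. So let $k\ge3$.

Set $M=T+1$ and $\omega=\eu^{2\pi\iu/M}$. Let $Z$ count the assignments of items to bins in which each of the first $k-1$ loads is congruent to $T$ modulo $M$. Each such load is either $T$ or at least $2T+1$. The second case would make the total exceed $kT$. Thus $Z$ counts exactly the assignments in which all $k$ loads equal $T$. By orthogonality of characters,
\[
M^{k-1}Z=\sum_{\theta\in\{0,\dots,M-1\}^{k-1}}\omega^{-T(\theta_1+\dots+\theta_{k-1})}\prod_{j=1}^{n'}\Bigl(1+\sum_{i=1}^{k-1}\omega^{s_j\theta_i}\Bigr).
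\]

Let $\kappa=\lfloor(k-1)/2\rfloor\ge(k-1)/3$ and $N=M^\kappa$. If $k-1$ is odd, we enumerate $\theta_{k-1}$ in an outer loop. Put $a=(\theta_1,\dots,\theta_\kappa)$ and $b=(\theta_{\kappa+1},\dots,\theta_{2\kappa})$. The sum over $a$ and $b$ is a sum of products with
\[
u_{a,j}=1+\sum_{i\le\kappa}\omega^{s_j\theta_i},\qquad v_{b,j}=\sum_{i>\kappa}\omega^{s_j\theta_i},\qquad\alpha_a=\omega^{-T\sum_{i\le\kappa}\theta_i},\qquad\beta_b=\omega^{-T\sum_{i>\kappa}\theta_i}.
\]
All these numbers have modulus at most $k$, and $n'\le6C\log N$. So Lemma~\ref{lem:complex} applies. The outer loop has at most $M$ iterations, so the total error is at most $M/3$. After dividing by $M^{k-1}$ and rounding, we obtain $Z$. The running time is
\[
M^{k-1-2\kappa}\,N^{2-\eps}(\log T)^{\Oh(1)}=T^{k-1-\kappa\eps}(\log T)^{\Oh(1)}\le\Oh(T^{(k-1)(1-\eps/4)}).\qedhere
\]
\end{proof}

By Theorem~\ref{thm:sop}, assumption $(\ast)$ holds with $\eps=\Omega(1/(C\log^4C))$. So Lemmas~\ref{lem:bp} and~\ref{lem:ss} prove Theorems~\ref{thm:bp} and~\ref{thm:ss}.

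\subsection{Two Consequences}

In \VSS, the items and the target are vectors of $d$ non-negative integers. Let $T$ bound the coordinates of the target.

\begin{corollary}\label{cor:vss}
For all constants $C\ge2$ and $d\ge1$, \VSS{} with $n\le Cd\log T$ items can be solved by a randomised algorithm in time $\Oh(T^{d(1-\eps')})$, where $\eps'=\Omega(1/(C\log^4C))$.
\end{corollary}
\begin{proof}
Discard the items with a coordinate above $T$, and read each vector as a number in base $nT+1$. No carries can occur. Apply Theorem~\ref{thm:ss} with $t=(nT+1)^d$.
\end{proof}

Without a bound on the density, the better of the $2^n\poly(n)$-time algorithm and the dynamic program gives time $2^{\delta n}T^{(k-1)(1-\Theta(\delta))}$. We improve this trade-off almost quadratically.

\begin{corollary}
For every $0<\delta\le1/2$, \BP{} can be solved by a randomised algorithm in time $\Oh(2^{\delta n}T^{(k-1)(1-\eps')})$, where $\eps'=\Omega(\sqrt\delta/\log^2(1/\delta))$.
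\end{corollary}
\begin{proof}
Let $C=\max\{2,\delta^{-1/2}/\log^2(1/\delta)\}$. If $n\le C(k-1)\log T$, use Theorem~\ref{thm:bp}. Otherwise $2^{\delta n/2}\ge T^{(k-1)C\delta/2}$, so the dynamic program runs in time $\Oh(2^{\delta n}T^{(k-1)(1-C\delta/2)})$.
\end{proof}

\section{The Permanent}\label{sec:per}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Let $W$ be the input matrix, assume that $n$ is large, and set
\[
m=\lfloor n/1100\rfloor,\qquad L=2^{20},\qquad q=L^2=2^{40}.
\]

\paragraph{Construction.}
For each set $R\subseteq[n]$ of $m$ rows, let $c_R$ be the permanent of the submatrix formed by these rows and the last $m$ columns. Ryser's formula computes all $c_R$ in time $\binom nm2^m\poly(n,b)$, which is negligible. Define
\[
f(x)=\sum_{|R|=m}c_R\,x^{[n]\setminus R}.
\]
Expand $\per W$ along the last $m$ columns, and apply Ryser's formula to each complementary submatrix. With $W_j$ denoting the $j$-th column of $W$, this gives
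\[
\per W=\sum_{|R|=m}c_R\sum_{Y\subseteq[n-m]}(-1)^{n-m-|Y|}\prod_{i\notin R}\sum_{j\in Y}W_{ij}=\sum_{Y\subseteq[n-m]}(-1)^{n-m-|Y|}f\Bigl(\sum_{j\in Y}W_j\Bigr).
\]
Split $[n-m]$ into two halves. Let $A$ and $B$ be the families of subsets of the two halves, and let $N=2^{\lceil(n-m)/2\rceil}$. For $Y\in A$ and $Y'\in B$, put
\[
u_Y=\sum_{j\in Y}W_j,\qquad v_{Y'}=\sum_{j\in Y'}W_j,\qquad\alpha_Y=(-1)^{n-m-|Y|},\qquad\beta_{Y'}=(-1)^{|Y'|}.
\]
This is an instance with value $\per W$. Its entries have absolute value at most $n2^b$, and $|c_R|\le(n2^b)^m$. So it is $\ell$-bounded for $\ell=\max\{L,b+\lceil\log n\rceil\}$.

We apply Lemma~\ref{lem:shrink}. Since $18\varphi(L)=360/2^{20}<0.000344$, it produces at most $\ell^62^{0.000344n}$ instances.

\paragraph{Solving one instance.}
Fix one of these instances, and write $u,v\in[q]^n$ for its vectors. Its polynomial $f'$ is an $S$-descendant of $f$ for some $S$. With $J=[n]\setminus S$, it therefore has the form
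\[
f'(x)=\sum_{R\subseteq J,\ |R|=m}c'_R\,x^{J\setminus R},
\]
where the coefficients $c'_R$ have $\Oh(n)$ bits. Every sum $u_i+v_i$ lies in $[2q]$, so it is non-zero and divides the constant $\Lambda=(2q)!$. Hence
\begin{equation}\label{eq:factor}
f'(u+v)=\frac{(u+v)^J}{\Lambda^m}\cdot G(u,v),\qquad\text{where }G(u,v)=\sum_Rc'_R\prod_{i\in R}\frac\Lambda{u_i+v_i}.
\end{equation}
We separate $u$ from $v$ by enumerating the possible values of $u|_R$:
\[
G(u,v)=\sum_R\ \sum_{y\in[q]^R}\iv{u|_R=y}\cdot\Bigl(c'_R\prod_{i\in R}\frac\Lambda{y_i+v_i}\Bigr).
\]
This is an inner product of a vector that depends only on $u$ and a vector that depends only on $v$. Both have integer coordinates of $\Oh(n)$ bits. By Fact~\ref{fact:binom}, their length is at most
\[
\binom nmq^m\le(1100\,\eu\cdot2^{40})^{n/1100}\le2^{0.047n}\le N^{0.1},
\]
where we used $N\ge2^{0.499n}$. We construct the vectors in time $N^{1.1}\poly(n)$. Lemma~\ref{lem:mm} then computes $G$ on all pairs in time $N^{2+o(1)}$. Given these values, \eqref{eq:factor} yields the value of the instance with $\poly(n)$ further time per pair.

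\paragraph{Running time.}
Each instance takes time $N^{2+o(1)}=2^{n-m+o(n)}$, and $1/1100>0.000909$. Since $|f|\le N$, the overhead of Lemma~\ref{lem:shrink} is $N\poly(n,b)$ per instance. The total time is at most
\[
2^{(1-0.000909+0.000344)n+o(n)}\,b^{\Oh(1)}\le\Oh(2^{0.9995n})\cdot b^{\Oh(1)}.
\]
Every step is deterministic.
\end{proof}

\section{Equivalence with Counting Orthogonal Vectors}\label{sec:ov}

We now show that long entries do not affect whether a uniform saving exists. The step that guesses values block by block follows Chen and Williams~\cite{CW19}.

\begin{lemma}\label{lem:ov}
Let $0<\eps'<\eps<1$. If \COV{} in dimension $c\log N$ can be solved in time $\Oh(N^{2-\eps})$ for every $c$, then \SoP{} with $n\le C\log N$ can be solved in time $\Oh(N^{2-\eps'})\cdot\ell^{\Oh(1)}$ for every $C$. Conversely, a saving for \SoP{} that holds for every $C$ gives the same saving for \COV{} for every $c$.
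\end{lemma}
\begin{proof}
Let $\eta=(\eps-\eps')/3$. As in Section~\ref{sec:sop}, assume that $C\ge2$ and $n=\lfloor C\log N\rfloor$. Choose a constant $L\ge2^{10}$ with $18C\varphi(L)\le\eta$, assume $\ell\ge L$, and let $q=L^2$. Lemma~\ref{lem:shrink} leaves at most $\ell^6N^\eta$ instances. Each non-trivial one has a polynomial $x^J$, entries in $[q]$, and non-negative weights of $\Oh(n)$ bits. Expanding the weights in binary reduces it to $\Oh(n^2)$ instances in which all weights are $1$.

Split $J$ into at most $\lceil n/r\rceil$ blocks of size at most $r$, for a constant $r$. The product of the sums $u_j+v_j$ over one block depends only on how often each value in $[2q]$ occurs. So it takes at most $(r+1)^{2q}$ values. If $r$ is large enough, then the number of tuples of block products is at most $(r+1)^{2q\lceil n/r\rceil}=\Oh(N^\eta)$. It suffices to count, for each tuple, the pairs $(a,b)$ that attain it.

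Fix a tuple, and introduce one coordinate for each block $U$ and each $y\in[q]^U$. The Boolean vector for $a$ has a $1$ in this coordinate if and only if $u_a|_U=y$. The vector for $b$ has a $1$ there if and only if $\prod_{j\in U}(y_j+v_{b,j})$ differs from the value prescribed for $U$. The two vectors are orthogonal exactly when $(a,b)$ attains the tuple. The dimension is at most $q^r\lceil n/r\rceil=\Oh(\log N)$. The total time is therefore $N^{2-\eps+2\eta}\poly(n,\ell)$, which is within the claimed bound.

For the converse, let $x,y\in\{0,1\}^d$. The product $(2-x_j-y_j)(1+x_j+y_j)$ is $0$ if $x_j=y_j=1$, and $2$ otherwise. So $2^d$ times the number of orthogonal pairs is a sum of products in dimension $2d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ov}]
We may assume $\eps<1$. By Lemma~\ref{lem:ov}, assumption $(\ast)$ holds with saving $\eps/2$ for every $C$. Given $\delta>0$, let $C=\max\{2,2/\delta\}$. If $n>C(k-1)\log T$, then the dynamic program runs in time $\Oh(n2^{\delta n/2})\le\Oh(2^{\delta n})$. Otherwise Lemma~\ref{lem:bp} gives time $\Oh(T^{(k-1)(1-\eps/8)})$. The same argument with Lemma~\ref{lem:ss} handles \SubS.
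\end{proof}

\section{Conclusion and Future Work}

We showed that the pseudopolynomial dynamic programs for \BP{} and \SubS{} are not optimal at any constant density, and that integer permanents can be computed exponentially faster than by Ryser's formula. Both results come from the Shrinking Lemma, which makes the entries so small that low-rank methods apply.

Whether \BP{} can be solved in time $2^{o(n)}T^{k-1-\eps}$ for a fixed $\eps>0$ remains open. By Lemma~\ref{lem:ov}, a uniform saving for \SoP{} is equivalent to one for \COV. An algorithm that avoids this barrier must therefore use the additive structure of the frequencies, which ours ignores.

\paragraph{Scheduling Problems.}
Our approach needs the jobs to contribute commuting factors. It does not cover the problems with release dates or due dates studied in~\cite{BDW26}, where the order of the jobs matters. Can their dynamic programs also be beaten at every constant density?

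\paragraph{Many Bins.}
When the number of bins is part of the input, time $\Oh((2-\eps)^n)$ is known under the asymptotic rank conjecture~\cite{DDGGW26}, but to our knowledge not unconditionally. In the inclusion--exclusion formula for this problem, each factor has high degree. In Ryser's formula each factor is a linear form, and our proof relies on this. Extending the method to factors of high degree seems the natural next step.

\begin{thebibliography}{99}
\small

\bibitem{ABHS22} A.~Abboud, K.~Bringmann, D.~Hermelin, and D.~Shabtay. SETH-based lower bounds for Subset Sum and Bicriteria Path. \emph{ACM Trans. Algorithms}, 18(1), 2022.

\bibitem{AWY15} A.~Abboud, R.~Williams, and H.~Yu. More applications of the polynomial method to algorithm design. In \emph{SODA}, 2015.

\bibitem{AW15} J.~Alman and R.~Williams. Probabilistic polynomials and Hamming nearest neighbors. In \emph{FOCS}, 2015.

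\bibitem{AKKN16} P.~Austrin, P.~Kaski, M.~Koivisto, and J.~Nederlof. Dense Subset Sum may be the hardest. In \emph{STACS}, 2016.

\bibitem{BF02} E.~Bax and J.~Franklin. A permanent algorithm with $\exp[\Omega(n^{1/3}/2\ln n)]$ expected speedup for 0-1 matrices. \emph{Algorithmica}, 32, 2002.

\bibitem{Bel57} R.~Bellman. \emph{Dynamic Programming}. Princeton University Press, 1957.

\bibitem{BGGKU22} V.~Bhargava, S.~Ghosh, Z.~Guo, M.~Kumar, and C.~Umans. Fast multivariate multipoint evaluation over all finite fields. In \emph{FOCS}, 2022.

\bibitem{Bjo16} A.~Bj\"orklund. Below all subsets for some permutational counting problems. In \emph{SWAT}, 2016.

\bibitem{BHL17} A.~Bj\"orklund, T.~Husfeldt, and I.~Lyckberg. Computing the permanent modulo a prime power. \emph{Inf. Process. Lett.}, 125, 2017.

\bibitem{BKKN25} A.~Bj\"orklund, P.~Kaski, T.~Koana, and J.~Nederlof. Kronecker scaling of tensors with applications to arithmetic circuits and algorithms. Preprint, 2025.

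\bibitem{BKW19} A.~Bj\"orklund, P.~Kaski, and R.~Williams. Generalized Kakeya sets for polynomial evaluation and faster computation of fermionants. \emph{Algorithmica}, 81, 2019.

\bibitem{BW19} A.~Bj\"orklund and R.~Williams. Computing permanents and counting Hamiltonian cycles by listing dissimilar vectors. In \emph{ICALP}, 2019.

\bibitem{Bri17} K.~Bringmann. A near-linear pseudopolynomial time algorithm for Subset Sum. In \emph{SODA}, 2017.

\bibitem{BDW26} K.~Bringmann, A.~D\"urr, and K.~W\k{e}grzycki. Tight (S)ETH-based lower bounds for pseudopolynomial algorithms for Bin Packing and multi-machine scheduling. arXiv:2603.12999, 2026.

\bibitem{CW16} T.~M. Chan and R.~Williams. Deterministic APSP, orthogonal vectors, and more: Quickly derandomizing Razborov--Smolensky. In \emph{SODA}, 2016.

\bibitem{CW19} Lijie Chen and R.~Williams. An equivalence class for orthogonal vectors. In \emph{SODA}, 2019.

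\bibitem{CMZ26a} Lin Chen, Y.~Mao, and G.~Zhang. Subset Sum and integer programming feasibility test in near-optimal time. arXiv:2610.12953, 2026.

\bibitem{CMZ26b} Lin Chen, Y.~Mao, and G.~Zhang. Refuting the Set Cover Conjecture via decision sparsification. arXiv:2612.05587, 2026.

\bibitem{Cla26} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, October 2026.

\bibitem{Cop82} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 11(3), 1982.

\bibitem{DDGGW26} A.~Dhar, A.~D\"urr, A.~Ghazy, J.~Greilhuber, and K.~W\k{e}grzycki. Faster exponential algorithms for multi-machine scheduling problems. arXiv:2608.12224, 2026.

\bibitem{HS74} E.~Horowitz and S.~Sahni. Computing partitions with applications to the knapsack problem. \emph{J. ACM}, 21(2), 1974.

\bibitem{JKMS13} K.~Jansen, S.~Kratsch, D.~Marx, and I.~Schlotter. Bin packing with fixed number of bins revisited. \emph{J. Comput. Syst. Sci.}, 79(1), 2013.

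\bibitem{JM26} C.~Jin and X.~Mao. Subset Sum in almost-linear time. arXiv:2610.20742, 2026.

\bibitem{KU11} K.~S. Kedlaya and C.~Umans. Fast polynomial factorization and modular composition. \emph{SIAM J. Comput.}, 40(6), 2011.

\bibitem{KKN26} T.~Koana, S.~Kumabe, and J.~Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.

\bibitem{LM69} E.~L. Lawler and J.~M. Moore. A functional equation and its application to resource allocation and sequencing problems. \emph{Management Science}, 16(1), 1969.

\bibitem{Li26} B.~Li. Counting perfect matchings and Hamiltonian cycles faster. In \emph{ICALP}, 2026.

\bibitem{LN10} D.~Lokshtanov and J.~Nederlof. Saving space by algebraization. In \emph{STOC}, 2010.

\bibitem{NPSW23} J.~Nederlof, J.~Pawlewicz, C.~M.~F. Swennenhuis, and K.~W\k{e}grzycki. A faster exponential time algorithm for Bin Packing with a constant number of bins via additive combinatorics. \emph{SIAM J. Comput.}, 52(6), 2023.

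\bibitem{Ope26a} OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.

\bibitem{Ope26b} OpenAI. Subset Sum in time $O(2^{0.49n})$. Preprint, October 2026.

\bibitem{RW25} L.~Rohwedder and K.~W\k{e}grzycki. Fine-grained equivalence for problems related to integer linear programming. In \emph{ITCS}, 2025.

\bibitem{RS62} J.~B. Rosser and L.~Schoenfeld. Approximate formulas for some functions of prime numbers. \emph{Illinois J. Math.}, 6(1), 1962.

\bibitem{Rot66} M.~H. Rothkopf. Scheduling independent tasks on parallel processors. \emph{Management Science}, 12(5), 1966.

\bibitem{Rys63} H.~J. Ryser. \emph{Combinatorial Mathematics}. Mathematical Association of America, 1963.

\end{thebibliography}

\end{document}
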